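\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\C}{\mathcal C}
\newcommand{\HH}{\mathcal H}
\newcommand{\K}{\mathcal K}
\newcommand{\LL}{\mathcal L}
\newcommand{\RR}{\mathcal R}
\newcommand{\PP}{\mathcal P}
\newcommand{\T}{\mathcal T}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\op}{\mathrm{op}}

\begin{document}
\title{Some conformally covariant nets for every subfactor.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Jones asked for a conformal field theory for every finite index subfactor, from which its standard invariant or quantum double can be read off. We construct one on the Minkowski half-plane. Every subfactor planar algebra, of any index and depth, gives a local M\"obius covariant net with a vacuum and positive energy. The subfactor measures the failure of duality for wedges, and its quantum double the failure of duality for all double cones above an arbitrarily small width. We also show that the standard invariants which come from a chiral conformal net on the \emph{line} are exactly the hyperfinite ones, whatever the net. The chiral problem on the circle remains open.
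\end{abstract}
\maketitle

\section{Introduction}

The goal set in \cite{J} is to start from an arbitrary finite index subfactor and build a conformal field theory that remembers it. Jones wants von Neumann algebras $\A(I)$, attached to the intervals of the circle, satisfying isotony, locality, diffeomorphism covariance and positivity of the energy. Subfactors are then to appear as inclusions $\A(I)\subseteq\A(I')'$, as they do for loop groups \cite{Wa}. His block spin construction works for every planar algebra, but it has no Hamiltonian and its symmetry group is Thompson's discrete group. In \cite{J3} he showed that continuity really does fail.

Positive results have come one family at a time. The problem for quantum doubles is formulated precisely in \cite{Bi}. The double of the Haagerup subfactor was realised only in 2026 \cite{Hu,Ri,Ar,DJX}, and further Haagerup--Izumi centres are treated in \cite{ER}. We know of no construction of a local, conformally covariant theory with positive energy that accepts an arbitrary subfactor as input.

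This paper gives one, on a different spacetime. We use the Minkowski half-plane, where boundary conformal field theory lives \cite{LR2}, or rather its completion $AdS_2$. Its points are the intervals of the circle, so the M\"obius group acts on it. Double cones $O$, wedges $W_J$, causal complements and width are defined in Section \ref{notions}.

\begin{main}\label{A}
Let $\PP$ be a subfactor planar algebra with loop parameter $\delta$, and let $\epsilon>0$. There is a local M\"obius covariant net $O\mapsto\A(O)$ on $AdS_2$ with two locally normal covariant representations $\pi_+$ and $\pi_X$. Both have positive energy, with finite dimensional eigenspaces for $L_0$, and:
\begin{itemize}
\item[(a)] $\pi_+$ is irreducible and has a unique vacuum vector, which is cyclic for every double cone of width $>\epsilon$.
\item[(b)] For every interval $J$, $\pi_X(\A(W_J))\subseteq\pi_X(\A(W_J'))'$ is a subfactor of index $\delta^2$ with standard invariant $\PP$.
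\item[(c)] For every double cone $O$ of width $>\epsilon$, $\pi_+(\A(O'))\subseteq\pi_+(\A(O))'$ is the quantum double (Longo--Rehren) inclusion of the even part of $\PP$.
\end{itemize}
\end{main}

So both the standard invariant and its double are obtained by Jones's recipe, and the double from the vacuum representation alone. There is no hypothesis of finite depth or amenability. The theorem covers the Asaeda--Haagerup and extended Haagerup subfactors, those with property (T), and Temperley--Lieb at every admissible index. Nothing like (b) can hold on the circle, where sectors have a unitary braiding and are therefore amenable \cite{LRo}.

If one wants to keep chiral locality and local diffeomorphisms, one may instead remove a point from the circle. A representation of a conformal net on the resulting line is called a \emph{soliton}. Here we can say exactly which standard invariants occur.

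\begin{main}\label{B}
Let $\B$ be any non-trivial conformal net on the circle. The standard invariants of the finite index inclusions $\pi(\B(\mathbb R_+))\subseteq\pi(\B(\mathbb R_-))'$, for $\pi$ a soliton on a separable Hilbert space, are exactly those of the finite index subfactors of the hyperfinite $\mathrm{III}_1$ factor. They include those of all hyperfinite $\mathrm{II}_1$ subfactors, hence all those of finite depth.
\end{main}

By \cite{DIT}, every soliton has positive energy and is covariant for the diffeomorphisms that fix the removed point with derivative $1$. The new solitons of \cite{DIT} have index one. See \cite{He} for the category of all solitons.

Neither theorem produces a chiral net on the whole circle, so both fall short of the problem as Jones posed it. The nets of Theorem \ref{A} have M\"obius symmetry only, and we say nothing about double cones narrower than $\epsilon$. In Theorem \ref{B} the rotations are lost, and the subfactor determines the representation but not the net.

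The idea behind Theorem \ref{A} is simple. In \cite{J} the boundary points of a disc are pinned to dyadic rationals. We give each boundary point a wave function in a positive energy representation of the M\"obius group, and let the number of points vary. Continuity and positivity are then automatic, and the work is to find local operators.

The ingredients have several sources. The diagrams are those of Guionnet, Jones and Shlyakhtenko \cite{GJS,JSW}, with the free quasi-free states of \cite{Sh}; type III constructions of this kind appear in \cite{GY}. The closest earlier work is \cite{DLR}, which builds non-local M\"obius covariant nets on the full Fock space, with no subfactor present. Obtaining local algebras from wedge algebras by a nuclearity estimate follows \cite{BL,BDL}, and is done for Fock spaces of this type in \cite{CL}. Our two-sided diagrams are a version of those in \cite{CJS}. The step that ties these together is Theorem \ref{normal}. It says that the vacuum is a normal state on the \emph{whole} quantum double, even at infinite depth. The local algebras are the commutants of these doubles. Theorem \ref{B} rests on a localised form of a tensor splitting argument of Connes \cite{Co}.

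\section{Some notions of planar algebra and modular theory.}\label{notions}

\subsection{Words.}
Fix a subfactor planar algebra $\PP$ \cite{J2}. It is spherical and positive definite. (For a non-extremal subfactor, use the minimal expectation.)

A \emph{word} is a finite row of vertical strings with alternating shading. The two empty words are $1_+$ and $1_-$, and $\bar w$ is the mirror image of $w$. We write $X^n$ for a word of length $n$, with the shading forced by the context, or beginning with $+$ if there is a choice. So $Xw$ and $wX$ are $w$ with one string added.

Let $\Hom(v,w)$ be the space of elements of $\PP$ with $v$ at the bottom (the inputs) and $w$ at the top (the outputs). We have composition, $\otimes$, $*$ and a cap $\ev\in\Hom(X^2,1_\pm)$. The inner product $\langle f,g\rangle$ is obtained by closing up $f^*g$. Inner products are antilinear in the first variable. By sphericity, bending a string from bottom to top is isometric, and $\|1_X\otimes g\|^2=\delta\|g\|^2$.

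A word is \emph{even} if both its ends are shaded $+$. The subobjects of even words form a tensor category $\C$, the even part of $\PP$.

\subsection{The one-particle space.}
Let $u$ be the irreducible representation of $G=PSL(2,\mathbb R)$ of lowest weight $h\in\{1,2,\dots\}$, on a Hilbert space $\K$. It extends antiunitarily to the orientation reversing M\"obius maps. For an interval $I\subset S^1$, let $I'$ be the complementary interval and $\Lambda_I(t)$ the dilations of $I$. We write $I\Subset J$ if $\bar I\subset J$. In that case some element of $G$ takes $J$ to $(-1,1)$ and $I$ to $(-e^{-\ell},e^{-\ell})$, for a unique $\ell=\ell(I,J)>0$.

There are closed real subspaces $\K(I)\subset\K$, covariant and increasing in $I$, with the following properties.
\begin{itemize}
\item[(K1)] $\K(I)\cap i\K(I)=0$ and $\K(I)+i\K(I)$ is dense. The operator $S_I(\xi+i\eta)=\xi-i\eta$ has polar decomposition $\Theta_I\Delta_I^{1/2}$, with $\Delta_I^{it}=u(\Lambda_I(-2\pi t))$.
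\item[(K2)] $\langle\xi,\eta\rangle$ is real for $\xi\in\K(I)$ and $\eta\in\K(I')$, and $\Delta_{I'}=\Delta_I^{-1}$.
\item[(K3)] The group $u(\Lambda_I(t))$ has Lebesgue spectrum. So it has no eigenvector in $\K^{\otimes n}$ for $n\geq1$.
\item[(K4)] If $I\Subset J$, there is a bounded operator $T$ with $T\Delta_I^{1/4}\xi=\Delta_J^{1/4}\xi$ for $\xi\in\K(I)$, and $|T|$ is unitarily equivalent to $e^{-\ell(I,J)L_0}$.
\end{itemize}
See \cite{BGL,DLR} for (K1)--(K3) and \cite{BDL} for (K4). The Hilbert--Schmidt norm of $T$ is given by $\|T\|_2^2=e^{-2h\ell}/(1-e^{-2\ell})$. Define $\ell_0>0$ by
\[
\delta e^{-2h\ell_0}=1-e^{-2\ell_0}.
\]
Then $\delta\|T\|_2^2<1$ exactly when $\ell>\ell_0$. Since $\ell_0\to0$ as $h\to\infty$, we fix $h$ so that $\ell_0\leq\epsilon$.

We will often use Takesaki's theorem \cite{Ta}. A von Neumann subalgebra invariant under the modular group of a cyclic and separating vector is the range of a faithful normal conditional expectation preserving the state. If the vector is also cyclic for the subalgebra, the two algebras are equal.

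\subsection{The spacetime.}
The point $(t,x)$ of the half-plane $x>0$ corresponds to the interval $(t-x,t+x)$. Two points are spacelike separated when one interval is strictly inside the other. Allowing all intervals of the circle gives $AdS_2$, with periodic time. For $I\Subset J$ we have the wedges and the double cone
\begin{gather*}
W_J=\{K:K\Subset J\},\qquad W_J'=\{K:J\Subset K\},\\
O(I,J)=\{K:I\Subset K\Subset J\}.
\end{gather*}
The \emph{width} of $O=O(I,J)$ is $\ell(I,J)$, and its causal complement is $O'=W_I\cup W_J'$. We call $O$ \emph{wide} if $\ell(I,J)>\ell_0$.

A \emph{local net} assigns von Neumann algebras to double cones, respecting inclusions, so that the algebras of $O(I_1,J_1)$ and $O(I_2,J_2)$ commute if $J_2\subseteq I_1$. The algebra of any other region is generated by those of the double cones in it.

\section{The Hilbert spaces.}

\subsection{Left and right fields.}
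\begin{definition}
For a word $w$ let
\[
\HH_w=\bigoplus_{n\geq0}\K^{\otimes n}\otimes\Hom(X^n,w),\qquad \HH=\bigoplus_w\HH_w,
\]
and let $U(g)=\bigoplus u(g)^{\otimes n}\otimes1$. We call $n$ the \emph{degree}.
\end{definition}

So a vector is an element of $\PP$ whose inputs are labelled by vectors of $\K$. The representation $U$ is continuous with positive energy, and $L_0$ has finite dimensional eigenspaces on each $\HH_w$. Write $\HH_\pm$ for $\HH_{1_\pm}$. The degree zero part of $\HH_\pm$ is spanned by the empty diagram $\Omega$.

A morphism $f\in\Hom(v,w)$ acts from $\HH_v$ to $\HH_w$ by composition, and as zero on the other summands. The identity of $w$ acts as the projection $p_w$ onto $\HH_w$.

\begin{definition}
For $\xi\in\K$ the \emph{left field} $\varphi(\xi)=c(\xi)+a(\xi)$ maps each $\HH_w$ to $\HH_{Xw}$ by
\begin{align*}
c(\xi)(\eta_1\otimes\dots\otimes\eta_n\otimes g)&=\xi\otimes\eta_1\otimes\dots\otimes\eta_n\otimes(1_X\otimes g),\\
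a(\xi)(\eta_1\otimes\dots\otimes\eta_n\otimes g)&=\langle\xi,\eta_1\rangle\,\eta_2\otimes\dots\otimes\eta_n\otimes g^\sharp .
\end{align*}
Here $g^\sharp$ is $g$ with its first input bent up around the left side, and $a(\xi)=0$ in degree zero. The \emph{right field} $\psi(\xi):\HH_w\to\HH_{wX}$ is the mirror image of $\varphi(\xi)$.
\end{definition}

The fields are bounded, real linear in $\xi$, and covariant under $U$.

\begin{lemma}\label{relations}
The following relations and their mirror images hold.
\begin{itemize}
\item[(1)] $\varphi(\xi)f=(1_X\otimes f)\varphi(\xi)$ on $\HH_v$, for $f\in\Hom(v,w)$.
\item[(2)] $\varphi(\xi)^*=(\ev\otimes1_w)\varphi(\xi)$ on $\HH_{Xw}$.
\item[(3)] $\varphi(\xi)\psi(\eta)=\psi(\eta)\varphi(\xi)$ if $\langle\xi,\eta\rangle$ is real.
\item[(4)] If $\xi_k$ are unit vectors tending weakly to $0$, then $\varphi(\xi_k)\varphi(\xi_k)^*\to1$ weakly on $\HH_{Xw}$ and $\varphi(\xi_k)^*\varphi(\xi_k)\to\delta$ weakly on $\HH_w$.
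\end{itemize}
\end{lemma}
\begin{proof}
(1) is clear. The adjoint of $g\mapsto1_X\otimes g$ closes the first string on the left, and the adjoint of bending is unbending. So composing with $\ev\otimes1_w$ turns $c(\xi)$ into $a(\xi)^*$ and $a(\xi)$ into $c(\xi)^*$, which is (2).

In (3) the two fields work at opposite ends of the tensor, except when one annihilates the vector that the other has just created from degree zero. Both orders then give the same diagram, an arc passing under $g$, with coefficients $\langle\xi,\eta\rangle$ and $\langle\eta,\xi\rangle$.

For (4), $a(\xi_k)$ and $c(\xi_k)^*$ tend strongly to $0$, while $a(\xi_k)a(\xi_k)^*=1$ on $\HH_{Xw}$ and $c(\xi_k)^*c(\xi_k)=\delta$.
\end{proof}

Each $\K(I)$ contains a sequence as in (4). So the vectors $\varphi(\xi)\HH_w$ with $\xi\in\K(I)$ are total in $\HH_{Xw}$, and the vectors $\varphi(\xi)^*\HH_{Xw}$ are total in $\HH_w$. The same holds for $\psi$.

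\begin{definition}
$\LL(I)$ is the von Neumann algebra on $\HH$ generated by all morphisms and the $\varphi(\xi)$ with $\xi\in\K(I)$. Define $\RR(I)$ in the same way with $\psi$. Put $M_v(I)=p_v\LL(I)p_v$ and $\tilde M_v(I)=p_v\RR(I)p_v$.
\end{definition}

By (1) and (2), the \emph{monomials} $m=f\varphi(\xi_1)\cdots\varphi(\xi_n)p_v$ span a weakly dense $*$-subalgebra of $\LL(I)$. Put $m\otimes1_X=(f\otimes1_X)\varphi(\xi_1)\cdots\varphi(\xi_n)p_{vX}$. By (1), (3) and (K2),
\begin{equation}\label{inter}
(m\otimes1_X)\psi(\eta)=\psi(\eta)m\qquad(\eta\in\K(I')).
\end{equation}
By (4), $m\otimes1_X$ is the weak limit of $\psi(\eta_k)m\psi(\eta_k)^*$ for suitable $\eta_k\in\K(I')$. So $m\mapsto m\otimes1_X$ is a well defined bounded $*$-homomorphism. It is strongly continuous on bounded sets, by \eqref{inter} and totality, so it extends to a normal endomorphism of $\LL(I)$.

Iterating defines $m\otimes1_w$, which commutes in the obvious sense with morphisms $1\otimes f$. Symmetrically we have $1_w\otimes\tilde m$ for $\tilde m\in\RR(I)$.

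\subsection{Two-sided monomials.}\label{twosided}
For intervals $I$ and $L$ let
\[
\T(I,L)=\bigoplus_{m,n\text{ even}}\K(I)^{\otimes m}\otimes\K(L)^{\otimes n}\otimes\Hom(X^{m+n},1_+),
\]
with algebraic sums and algebraic tensor products over $\mathbb R$. For lists $\xi=(\xi_1,\dots,\xi_m)$ and $\eta=(\eta_1,\dots,\eta_n)$ and an element $y=\xi\otimes\eta\otimes x$, set
\[
\pi(y)=x\,\varphi(\xi_1)\cdots\varphi(\xi_m)\,\psi(\eta_n)\cdots\psi(\eta_1)\quad\text{on }\HH_+ .
\]
Make $\T(I,L)$ a $*$-algebra by
\begin{align*}
(\xi\otimes\eta\otimes x)(\xi'\otimes\eta'\otimes x')&=\xi\xi'\otimes\eta'\eta\otimes x(1_{X^m}\otimes x'\otimes1_{X^n}),\\
(\xi\otimes\eta\otimes x)^*&=\xi^{\rm rev}\otimes\eta^{\rm rev}\otimes x^\dagger .
\end{align*}
Here rev reverses a list, and $x^\dagger$ is $x^*$ with its first $m$ outputs bent down on the left and its last $n$ on the right. The map $x\mapsto x^\dagger$ is an antiunitary involution.

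If $I$ and $L$ are disjoint, Lemma \ref{relations} shows that $\pi$ is a $*$-representation, and that
\[
\pi(\T(I,L))''=p_+\big(\LL(I)\vee\RR(L)\big)p_+=:S(I,L).
\]

Expanding the fields gives the Wick formula
\begin{equation}\label{wick}
\pi(y)\Omega=\sum_\sigma c(\sigma)\,(\text{unpaired vectors})\otimes x_\sigma .
\end{equation}
The sum is over non-crossing partial pairings $\sigma$ of the row $\xi_1,\dots,\xi_m,\eta_1,\dots,\eta_n$ with no unpaired point inside an arc. The morphism $x_\sigma$ is $x$ with the paired inputs joined. The weight $c(\sigma)$ is the product over pairs of $\langle\xi_i,\xi_j\rangle$ ($i<j$), $\langle\eta_j,\eta_i\rangle$ ($i<j$) or $\langle\xi_i,\eta_j\rangle$. The empty pairing contributes $y$ itself, and all other terms have lower degree.

There is a second representation, in which the left and right fields are uncorrelated. Repeat the construction with $\K\oplus\K$ in place of $\K$, putting the $\xi$'s in the first summand and the $\eta$'s in the second. Then \eqref{wick} holds without the mixed pairs. Let $\pi_0$ be the resulting representation on the cyclic subspace of the vacuum $\Omega_0$. By induction on the degree, $y\mapsto\pi_0(y)\Omega_0$ is a bijection of $\T(I,L)$ onto $\T(I,L)$, regarded as a dense subspace of
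\[
\HH_0=\bigoplus_{m,n\text{ even}}\K^{\otimes m}\otimes\K^{\otimes n}\otimes\Hom(X^{m+n},1_+).
\]
This Hilbert space does not depend on $I$ and $L$. Let $U_0$ be the diagonal action of $G$ on it, and put $S_0(I,L)=\pi_0(\T(I,L))''$.

\begin{proposition}\label{modular}
The vector $\Omega_0$ is cyclic and separating for $S_0(I,L)$, with modular operator
\[
\Delta=\bigoplus\Delta_I^{\otimes m}\otimes\Delta_L^{\otimes n}\otimes1,
\]
and $S_0(I,L)$ is a type $\mathrm{III}$ factor. Likewise $M_\pm(I)$ and $\tilde M_\pm(I)$ are type $\mathrm{III}$ factors for which $\Omega$ is cyclic and separating, with modular group $U(\Lambda_I(-2\pi t))$.
\end{proposition}
\begin{proof}
Let $\mathbf S$ be the closed antilinear operator which applies $S_I$ and $S_L$ to the vectors, reverses both lists and sends $x$ to $x^\dagger$. Its modulus is $\Delta^{1/2}$, and $\pi_0(\T(I,L))\Omega_0$ is a core for it.

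Reversing a list conjugates the weights in \eqref{wick}, and $\dagger$ carries $x_\sigma$ to $(x^\dagger)_{\sigma^{\rm rev}}$. Hence $\mathbf S\pi_0(y)\Omega_0=\pi_0(y^*)\Omega_0$. So the involution is closable, and by the theory of left Hilbert algebras \cite{Ta}, $\Omega_0$ is separating and $\mathbf S$ is the Tomita operator.

By (K3) the only $\Delta^{it}$-invariant vectors are the multiples of $\Omega_0$. So the centraliser is trivial, and $S_0(I,L)$ is a type III factor. For $M_\pm(I)$ and $\tilde M_\pm(I)$, use the same argument with $n=0$ or $m=0$.
\end{proof}

\begin{proposition}\label{commutant}
We have $\tilde M_\pm(I')'=M_\pm(I)$. The commutant $\RR(I')'$ consists of the operators $\bigoplus_w m_{e(w)}\otimes1_w$, where $m_\pm\in M_\pm(I)$ and $e(w)$ is the shading at the left end of $w$. In particular $\RR(I')'\subseteq\LL(I)$. The mirror statement holds for $\LL(I)'$, and every $M_v(I)$ is a type $\mathrm{III}$ factor.
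\end{proposition}
\begin{proof}
The algebra $\tilde M_\pm(I')$ commutes with $M_\pm(I)$, is invariant under the modular group, and has $\Omega$ as a cyclic vector. So it is the whole commutant, by Takesaki's theorem.

The operators described commute with $\RR(I')$, by \eqref{inter}. Conversely, an element of $\RR(I')'$ preserves each $\HH_w$ and restricts on $\HH_\pm$ to an element of $M_\pm(I)$. It is determined by these restrictions, since the right fields generate every $\HH_w$ from $\HH_\pm$.

By the mirror statement $\LL(I)$ is a sum of two type III factors, one for each shading of the right end. So $p_v\LL(I)p_v$ is a type III factor.
\end{proof}

\subsection{The subfactor.}
Fix an interval $J$ and put $M_k=M_{X^k}(J)$. Include $M_k$ in $M_{k+1}$ by $m\mapsto m\otimes1_X$. The next result is the analogue of the main theorem of \cite{GJS}, but dilations make the relative commutants easy to compute.

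\begin{theorem}\label{tower}
$M_0\subset M_1\subset M_2\subset\cdots$ is a Jones tower of index $\delta^2$, with standard invariant $\PP$.
\end{theorem}
\begin{proof}
Let $r=1_{X^k}\otimes\ev:\HH_{X^{k+2}}\to\HH_{X^k}$. Then $E_k(m)=\delta^{-1}r(m\otimes1_X)r^*$ is a normal conditional expectation from $M_{k+1}$ onto $M_k$. The projection $e=\delta^{-1}r^*r\in M_{k+2}$ satisfies
\[
eme=E_k(m)e,\qquad E_{k+1}(e)=\delta^{-2},\qquad ye=\delta^2E_{k+1}(ye)e
\]
for $m\in M_{k+1}$ and $y\in M_{k+2}$. On monomials these identities are isotopies, and they extend by normality.

If $E_k(m^*m)=0$ then $me=0$, so $m=\delta^2E_{k+1}(me)=0$. Thus $E_k$ is faithful. Since $M_{k+2}$ is a factor and $M_{k+2}e=M_{k+1}e$, it is generated by $M_{k+1}eM_{k+1}$. So it is the basic construction, and the index is $\delta^2$.

Let $w=X^k$. Clearly $\End(w)\subseteq M_0'\cap M_k$. The latter algebra is finite dimensional and invariant under $\Ad U(\Lambda_J(t))$, so it is spanned by eigenoperators. Let $y$ be one, and let $g\in\Hom(1_+,w\bar w)\subset\HH_{w\bar w}$ be the diagram of nested cups. The vector $(y\otimes1_{\bar w})g$ is an eigenvector of the dilations, so it has degree zero by (K3). It is therefore $(f\otimes1_{\bar w})g$ for some $f\in\End(w)$.

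By \eqref{inter}, $(y-f)\otimes1_{\bar w}$ kills all the vectors
\[
(1_w\otimes x)\psi(\eta_n)\cdots\psi(\eta_1)g,\qquad \eta_i\in\K(J'),\ x\in\Hom(\bar wX^n,\bar w).
\]
These are total in $\HH_{w\bar w}$, by induction on the degree and the isomorphism $\Hom(\bar wX^n,\bar w)\cong\Hom(X^n,w\bar w)$. So $y=f$, and $M_0'\cap M_k=\End(w)$.

Now write $w=Xw'$. Then $1_X\otimes\End(w')$ commutes with $M_1$. Conversely suppose that $f\in\End(w)$ commutes with $\varphi(\xi)\varphi(\xi)^*\in M_1$, for some non-zero $\xi\in\K(J)$. Apply both products to $g$ and compare the terms of degree two. Writing $\flat$ for bending the first output down on the left, and omitting $\otimes1_{\bar w}$, we get
\[
f(1_X\otimes g^\flat)=1_X\otimes(fg)^\flat .
\]
Closing the first string on the left gives $f=\delta^{-1}1_X\otimes f_0$, where $f_0$ is $f$ with its first string closed. So $M_1'\cap M_k=1_X\otimes\End(w')$.

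The two rows of relative commutants, with their Jones projections and expectations, are thus those of $\PP$.
\end{proof}

\section{Calculation of the vacuum coefficient.}

We now compare $\pi$ with $\pi_0$. The representation $\pi_0$ is easy to identify, but the local algebras will be commutants in $\pi$.

\subsection{Normality.}
\begin{theorem}\label{normal}
If $O(I,J)$ is wide, then $\pi_0(y)\mapsto\pi(y)$ extends to an isomorphism of von Neumann algebras $\theta:S_0(I,J')\to S(I,J')$.
\end{theorem}
\begin{proof}
Put $\omega(y)=\langle\Omega,\pi(y)\Omega\rangle$ for $y\in\T(I,J')$. By \eqref{wick} this is a sum over complete non-crossing pairings. In such a pairing the mixed pairs are nested, and the remaining pairs form one of the partial pairings which occur in $\pi_0(y)\Omega_0$. Therefore
\[
\omega(y)=F(\pi_0(y)\Omega_0),
\]
where the linear functional $F$ vanishes on the summands with $m\neq n$, and on the summand $m=n=j$ is
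\[
F(\xi\otimes\eta\otimes x)=(x\circ g_j)\prod_{i=1}^j\langle\xi_{j+1-i},\eta_i\rangle .
\]
Here $g_j\in\Hom(1_+,X^{2j})$ consists of $j$ nested cups. The functional $x\mapsto x\circ g_j$ has norm $\delta^{j/2}$.

For $\xi\in\K(I)$ we have $\Theta_I\Delta_I^{1/4}\xi=\Delta_I^{1/4}\xi$. So for $\eta\in\K(J')$, (K2) and (K4) give
\[
\langle\xi,\eta\rangle=\langle\Delta_J^{1/4}\xi,\Delta_J^{-1/4}\eta\rangle=\beta(\Delta_I^{1/4}\xi,\Delta_{J'}^{1/4}\eta),
\]
where $\beta(\alpha_1,\alpha_2)=\langle T\Theta_I\alpha_1,\alpha_2\rangle$. The form $\beta$ is complex bilinear, and defines a functional of norm $\|T\|_2$ on $\K\otimes\K$. It follows that $F=\langle\zeta,\Delta^{1/4}\,\cdot\,\rangle$ for a vector $\zeta\in\HH_0$ with
\[
\|\zeta\|^2=\sum_{j\text{ even}}\big(\delta\|T\|_2^2\big)^j<\infty .
\]
By Cauchy--Schwarz and Proposition \ref{modular},
\[
|\omega(y)|^2\leq\|\zeta\|^2\,\|\pi_0(y)\Omega_0\|\,\|\Delta^{1/2}\pi_0(y)\Omega_0\|=\|\zeta\|^2\,\|\pi_0(y)\Omega_0\|\,\|\pi_0(y)^*\Omega_0\| .
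\]
So $\omega$ is $*$-strongly continuous on $\pi_0(\T(I,J'))$, and extends to a normal state of $S_0(I,J')$. Since $\Omega$ is cyclic for $\pi$, the GNS representation of this state is a normal extension of $\pi$. It is faithful because $S_0(I,J')$ is a factor.
\end{proof}

In particular $M_+(I)\subset M_+(J)$ is split for wide double cones. (A remark at the end of \cite{DLR}, given without proof, says that the nets there are not even distally split. The estimate above, like the criterion of \cite{BDL}, gives the opposite conclusion.)

\subsection{The quantum double.}
Suppose that $\C$ is realised as a full category of endomorphisms $\rho_v$ of a type III factor $M$. Its \emph{Longo--Rehren inclusion} is the crossed product $M\otimes M^{\op}\subset S$ by the canonical algebra $\bigoplus_a a\boxtimes a^{\op}$, the sum being over the simple objects. See \cite{LR1} for finite depth and \cite{Ma,JP} in general. It is the type III form of Popa's symmetric enveloping inclusion. For finite depth the associated braided category is the Drinfeld centre of $\C$ \cite{Iz,Mu}.

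Concretely, $S$ is generated over $M\otimes M^{\op}$ by elements $\Psi(x)$, natural and linear in $x\in\Hom(vw,1_+)$, which intertwine $\rho_v\otimes\rho_{\bar w}^{\op}$ with the identity. They multiply by nesting the $x$'s, and their adjoints are given by $\dagger$. There is a faithful normal expectation onto $M\otimes M^{\op}$ which replaces $x$ by its orthogonal projection onto $\Hom(v,1_+)\otimes\Hom(w,1_+)$. These data determine the inclusion.

\begin{proposition}\label{double}
If $O(I,J)$ is wide, then $M_+(I)\vee\tilde M_+(J')\subseteq S(I,J')$ is the Longo--Rehren inclusion of $\C$.
\end{proposition}
\begin{proof}
Write $M=M_+(I)$, $\tilde M=\tilde M_+(J')$ and $N=M\vee\tilde M$. The algebra $\theta^{-1}(N)$ is invariant under $\Delta^{it}$. Its cyclic subspace in $\HH_0$ is $\HH_+\otimes\HH_+$, obtained by replacing $\Hom(X^{m+n},1_+)$ with $\Hom(X^m,1_+)\otimes\Hom(X^n,1_+)$. So $N\cong M\otimes\tilde M$, and Takesaki's theorem gives a faithful normal expectation $E:S(I,J')\to N$, implemented by the projection onto that subspace.

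This projection composes $x$ with $q\otimes1$, where $q$ projects onto the copies of the unit object in $X^m$. It therefore commutes with the operations $x\mapsto x_\sigma$ that occur in $\pi_0(y)\Omega_0$. So $E$ acts on a two-sided monomial by projecting $x$.

For each even word $v$, Proposition \ref{commutant} allows us to choose a unitary $u_v:\HH_+\to\HH_v$ in $\LL(I)$. Put $\rho_v(m)=u_v^*(m\otimes1_v)u_v$. By the computation of relative commutants in Theorem \ref{tower}, the intertwiners from $\rho_v$ to $\rho_{v'}$ are exactly $u_{v'}^*\Hom(v,v')u_v$. The unitaries
\[
t_{v,v'}=u_{vv'}^*(u_v\otimes1_{v'})u_{v'}\in M
\]
identify $\rho_{v'}\rho_v$ with $\rho_{vv'}$. So the $\rho_v$ realise $\C$, with the order of composition reversed as usual in passing from bimodules to endomorphisms.

Take an orientation reversing M\"obius map from $I$ onto $J'$. Combined with the reflection of diagrams and of tensors, it gives an antiunitary on $\HH$ which carries $\LL(I)$ onto $\RR(J')$. It identifies $\tilde M$ with $M^{\op}$. Let $\tilde u_w$ be the image of $u_{\bar w}$, and define $\tilde\rho_w$ from it. Then $\tilde\rho_w=\rho_{\bar w}^{\op}$.

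For $x\in\Hom(vw,1_+)$ set
\[
\Psi(x)=x\,(u_v\otimes1_w)\,\tilde u_w\in S(I,J').
\]
Every two-sided monomial has the form $\Psi(x)n$ with $n\in N$. By Lemma \ref{relations} and \eqref{inter},
\begin{gather*}
\Psi(x)\,\rho_v(m)\tilde\rho_w(\tilde m)=m\tilde m\,\Psi(x),\\
\Psi(x)\Psi(x')=\Psi\big(x(1_v\otimes x'\otimes1_w)\big)\,t_{v,v'}\,\tilde t_{w,w'},
\end{gather*}
where $\tilde t$ is the mirror image of $t$. Naturality is immediate. The formulae for the adjoint and for $E$ pass from monomials to the $\Psi(x)$ by normality. These are the defining relations.
\end{proof}

\section{The net on the half-plane.}

\begin{definition}
For $O=O(I,J)$ let
\[
\A(O)=\big(\LL(I)\vee\RR(J')\big)'\subseteq B(\HH),
\]
and let $\pi_w$ be the restriction to $\HH_w$.
\end{definition}

So a local observable is an operator that commutes with the planar algebra, with the left fields in $I$, and with the right fields outside $J$.

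Isotony and covariance are clear. If $J_2\subseteq I_1$ then Proposition \ref{commutant} gives
\[
\A(O(I_2,J_2))\subseteq\RR(J_2')'\subseteq\LL(J_2)\subseteq\LL(I_1)\subseteq\A(O(I_1,J_1))',
\]
which is locality. Any two words are related by adding and removing strings at the ends. So by Lemma \ref{relations}(4), every $p_w$ has central support $1$ in $\LL(I)\vee\RR(J')$, and every $\pi_w$ is faithful on $\A(O)$. Moreover
\begin{equation}\label{dual}
\pi_+(\A(O))'=S(I,J').
\end{equation}
For a double cone $O=O(I,J)$ we now write $S(O)$, $S_0(O)$ and $\T(O)$ for the algebras of the pair $(I,J')$.

\begin{proposition}\label{RS}
If $O$ is wide then $\Omega$ is cyclic for $\pi_\pm(\A(O))$.
\end{proposition}
\begin{proof}
The two shadings are treated alike, so consider $\pi_+$. Choose wide double cones $O_1\subset O_2\subset O$, each with closure inside the next. Let $\mathcal W$ be generated by all the $\pi_+(\A(gO_2))$, $g\in G$.

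We first run the usual Reeh--Schlieder argument. Suppose that a matrix coefficient of $U$ vanishes on an open subset of $G$. By positivity of the energy it vanishes on the translates of that set under any conjugate of the translation group. These subgroups generate $G$, so it vanishes identically. If $\alpha\perp\pi_+(\A(O))\Omega$ and $x_i\in\pi_+(\A(O_2))$, then
\[
\langle\alpha,U(g_1)x_1U(g_2)x_2\cdots U(g_k)x_k\Omega\rangle
\]
vanishes for $g_i$ near the identity. Taking one variable at a time, it vanishes for all $g_i$. Hence $\alpha\perp\mathcal W\Omega$.

It remains to show that the projection $q$ onto the closure of $\mathcal W\Omega$ is $1$. It commutes with $U$, and $q\in\mathcal W'\subseteq S(O_2)$ by \eqref{dual}. Let $\theta:S_0(O_1)\to S(O_1)$ be the isomorphism of Theorem \ref{normal}. It carries $S_0(O_2)$ onto $S(O_2)$.

For $g$ near the identity we have $gO_2\supseteq O_1$, and
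\[
\theta\big(U_0(g)yU_0(g)^*\big)=U(g)\theta(y)U(g)^*\qquad(y\in S_0(O_2)).
\]
Indeed this holds on $\pi_0(\T(O_2))$, and both sides are normal in $y$. So $\theta^{-1}(q)\Omega_0$ is invariant under $U_0(g)$ for $g$ near the identity, hence for all $g$. It is therefore a multiple of $\Omega_0$. Since $\Omega_0$ is separating, $q$ is a scalar, and $q=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
We have $\A(W_J)\subseteq\RR(J')'$, so $\pi_\pm(\A(W_J))\subseteq M_\pm(J)$. This subalgebra is invariant under the dilations of $J$, which are the modular group. It has $\Omega$ as a cyclic vector, because a wedge contains wide double cones. By Takesaki's theorem, and its mirror image,
\[
\pi_\pm(\A(W_J))=M_\pm(J),\qquad\pi_\pm(\A(W_J'))=\tilde M_\pm(J').
\]
These two factors are each other's commutants, so $\pi_+$ is irreducible. The invariant vectors in $\HH_+$ are the multiples of $\Omega$. With Proposition \ref{RS} this proves (a).

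We also get $\pi_+(\A(O'))=M_+(I)\vee\tilde M_+(J')$ for $O=O(I,J)$. So (c) follows from \eqref{dual} and Proposition \ref{double}.

On $\HH_X$, Proposition \ref{commutant} now gives
\[
\pi_X(\A(W_J))=M_+(J)\otimes1_X,\qquad\pi_X(\A(W_J'))=1_X\otimes\tilde M_-(J')=\LL(J)'p_X .
\]
The commutant of the second algebra is $p_X\LL(J)p_X=M_1$. So the inclusion in (b) is $M_0\subset M_1$, and Theorem \ref{tower} applies.
\end{proof}

\section{Chiral nets on the line.}

Let $\B$ be a non-trivial diffeomorphism covariant local net on the circle, with unique vacuum $\Omega$ and vacuum state $\omega$. Identify the circle minus a point with $\mathbb R$. A \emph{soliton} is a family of normal representations of the $\B(I)$ on one Hilbert space, compatible with inclusions, where $I$ runs over the bounded intervals and half-lines.

We use the following facts. The algebra $M=\B(\mathbb R_+)$ is a $\mathrm{III}_1$ factor, generated by the $\B((1/k,k))$. Its commutant is $\B(\mathbb R_-)$, and its modular conjugation $\Theta$ satisfies $\Theta\B(I)\Theta=\B(-I)$. The net is split \cite{MTW}, so $M$ is hyperfinite. By \cite{Ha} it is isomorphic to $R_\infty=\bigotimes_1^\infty(M_3(\mathbb C),\chi)$ for a suitable faithful state $\chi$, and $M\cong M\otimes R_\infty$.

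The point is that such a tensor factor can be pushed out to infinity.

\begin{lemma}\label{split}
There are numbers $0<a_1<b_1<a_2<b_2<\cdots$ tending to infinity and unital copies $D_n\subset\B((a_n,b_n))$ of $M_3(\mathbb C)$ such that $R=\bigvee_nD_n$ is isomorphic to $R_\infty$ and $M=R\otimes R^c$, where $R^c=R'\cap M$.
\end{lemma}
\begin{proof}
For a unital embedding $j:M_3(\mathbb C)\to M$, let $E_j=\chi\otimes\mathrm{id}$ be the expectation of $M$ onto the relative commutant of its image. Since $M\cong M\otimes R_\infty$, we can make $\|\omega\circ E_j-\omega\|$ as small as we like by using a distant tensor factor of $R_\infty$.

Any such $j$ is $\Ad v\circ j_0$, where $j_0$ is a fixed embedding into $\B((1,2))$ and $v\in M$ is unitary. The functional $\omega\circ E_j$ depends norm continuously on $v$, for the $*$-strong topology. By Kaplansky's theorem we may therefore take $v$, and hence the image of $j$, in some $\B((1/k,k))$. Dilations preserve $M$ and $\omega$, and they move this interval as far to the right as we wish. So we may choose the $D_n$ inductively, with commuting expectations $E_n$ such that $\|\omega\circ E_n-\omega\|\leq2^{-n}$.

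For $y\in\B((0,b))$ put $\omega_y=\omega(y^*\,\cdot\,y)$. If $a_n>b$ then $y$ commutes with $D_n$, so
\[
\|\omega_y\circ E_n-\omega_y\|\leq2^{-n}\|y\|^2 .
\]
The $\omega_y$ span a dense subspace of $M_*$. Hence the preadjoints of $E_{n+1}\cdots E_k$ converge pointwise in norm as $k\to\infty$. The limit is a normal expectation $F_n$ onto $(\bigvee_{k>n}D_k)'\cap M$, and $F_n(x)\to x$ weakly as $n\to\infty$.

The range of $F_n$ is $D_1\vee\dots\vee D_n\vee R^c$, so $M=R\vee R^c$. The normal state $\omega\circ F_0$ is the product of $\bigotimes\chi$ on $R$ and $\omega$ on $R^c$. Its GNS representation is faithful because $M$ is a factor, and it gives the tensor product decomposition.
\end{proof}

Write $R=R_{\leq n}\otimes R_{>n}$, according to the first $n$ factors $D_k$. By uniqueness of the standard form, the vacuum Hilbert space is $L^2(R)\otimes H^c$ with $H^c=L^2(R^c)$, and $\Theta R\Theta$ is the right action $R^{\op}$ on the first factor.

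\begin{theorem}\label{solitons}
Every $R$--$R$ bimodule $Y$ defines a soliton $\pi_Y$ on $Y\otimes H^c$. The intertwiners from $\pi_Y$ to $\pi_Z$ are exactly the operators $f\otimes1$ with $f:Y\to Z$ a bimodule map. The inclusion $\pi_Y(\B(\mathbb R_+))\subseteq\pi_Y(\B(\mathbb R_-))'$ is the inclusion $R\subseteq(R^{\op})'$ on $Y$, tensored with $R^c$.
\end{theorem}
\begin{proof}
Let $I=(a,\infty)$. For large $n$ the algebra $\Theta R_{>n}\Theta\subseteq\B((-\infty,-a_{n+1}))$ commutes with $\B(I)$. So
\[
\B(I)\subseteq(\Theta R_{>n}\Theta)'=(R\otimes R_{\leq n}^{\op})\otimes B(H^c).
\]
Since $R_{\leq n}$ is finite dimensional, $R\otimes R_{\leq n}^{\op}$ acts normally on any bimodule $Y$. This gives a normal representation of $\B(I)$ on $Y\otimes H^c$, independent of $n$.

Left half-lines are treated in the same way, using $R_{\leq n}\otimes R^{\op}$. If $I$ is bounded then $\B(I)\subseteq(R_{\leq n}\otimes R_{\leq n}^{\op})\otimes B(H^c)$ for large $n$, and there the two prescriptions agree. So we have a soliton.

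By construction $\B(\mathbb R_+)=R\otimes R^c$ and $\B(\mathbb R_-)=R^{\op}\otimes(R^c)'$ act through the left and right actions on $Y$. This gives the last statement. Since $R^c$ is a factor, an intertwiner for these two algebras is $f\otimes1$ with $f$ a bimodule map. Conversely any such operator intertwines all the $\B(I)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Let $N\subset Q$ be a finite index inclusion of hyperfinite $\mathrm{III}_1$ factors. Choose isomorphisms $N\cong R\cong Q$, and let $Y$ be $L^2(Q)$ as an $N$--$Q$ bimodule. The inclusion of $\pi_Y$ is $(N\subset Q)\otimes R^c$, which has the same standard invariant as $N\subset Q$.

A hyperfinite $\mathrm{II}_1$ subfactor is first tensored with $R_\infty$. Every standard invariant of finite depth, indeed every amenable one, comes from such a subfactor \cite{Po}.

Conversely, for any soliton on a separable Hilbert space, both $\pi(\B(\mathbb R_+))$ and $\pi(\B(\mathbb R_-))'$ are hyperfinite $\mathrm{III}_1$ factors.
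\end{proof}

\section{Remarks.}

1) The commutant of $\pi_X(\A)$ is $M_0'\cap M_1$, so $\pi_X$ is irreducible when $\PP$ is. Taking Temperley--Lieb, every number in $\{4\cos^2\pi/n\}\cup[4,\infty)$ is the index of an irreducible M\"obius covariant positive energy representation of a local net on $AdS_2$.

2) The net of Theorem \ref{A} knows the two tensor factors in (c), since they are wedge algebras. As a bimodule over the first one, $L^2(S)$ is a sum of multiples of the simple objects of $\C$, and all of them occur. So the vacuum representation determines the even part $\C$ itself, and not only its double.

3) Take $\B$ in Theorem \ref{B} to be the net of $LSU(2)$ at level one, all of whose sectors on the circle have index $1$. Once the loops are required to be trivial near one point, the same net produces every hyperfinite standard invariant. The rigidity of Wassermann's subfactors thus depends entirely on that one point.

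4) Can the minimal width in Theorem \ref{A} be removed? If the split property held at all widths, the wedge algebras would be hyperfinite, so this would put $\PP$ on a hyperfinite factor. For finite depth that is no obstruction. Such a net would be a natural next step towards the chiral problem.

\end{document}
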